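\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\conv}{\mathrm{conv}}
\newcommand{\aff}{\mathrm{aff}}
\newcommand{\one}{\mathbf 1}
\def\st{\,|\,}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{claim}{Claim}

\begin{document}
\title{Rounds of Gomory cuts and of minimal inequalities\\
for bounded integer programs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the order of the largest Chv\'atal rank of a polytope in
$[0,u]^n$, for every fixed $u$. It is $\Theta(n^2)$ for $u=1,2$ and
$\Theta(n^2\log n)$ for $u\geq 3$. The case $u=1$ closes the gap between the
upper bound of Eisenbrand and Schulz and the lower bound of Rothvo{\ss} and
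Sanit\`a. For $u\geq 3$ the answer remains $\Theta(n^2\log n)$ even if each
round adds all split cuts, or all minimal inequalities that can be derived
from a fixed number of rows.
\end{abstract}

\section{Introduction}

Let $P\subseteq[0,u]^n$ be the linear relaxation of a pure integer program
whose $n$ variables take values in $\{0,1,\ldots,u\}$. We assume that $P$ is a
rational polytope and write $P_I=\conv(P\cap\Z^n)$. Choose a basis, with
nonbasic slack variables $s_1,\ldots,s_n$, and an integral $k\times n$ matrix
$\pi$. The $k$ tableau rows that express $\pi x$ give the relaxation
\begin{equation}\label{eq:rows}
\pi x=f+\sum_{j=1}^n r^js_j,\qquad \pi x\in S,\quad s\geq 0,
\end{equation}
where $S$ consists of the integral points of a rational polyhedron containing
$\pi(P)$.

Basu, Conforti, Cornu\'ejols and Zambelli~\cite{BCCZ} found the best formulas
for deriving cuts from~\eqref{eq:rows}. When $\dim(S)=k$ and
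$f\in\conv(S)\setminus\Z^k$, these are the {\em minimal inequalities}
$\sum_j\psi_B(r^j)s_j\geq1$. Here $B=\{y\st a_i(y-f)\leq1 \mbox{ for all }i\}$
is a maximal convex set with no point of $S$ in its interior, and
$\psi_B(r)=\max_i a_ir$. The reason for studying such cuts is the hope that
they lead to $P_I$ faster than the fractional cuts of Gomory~\cite{Gomory}.
This paper asks how many rounds of each kind of cut are needed in the worst
case.

One round of Gomory cuts replaces $P$ by its Chv\'atal closure~\cite{Chvatal}
$$P'=\{x\st cx\leq\lfloor\max_{y\in P}cy\rfloor \mbox{ for all } c\in\Z^n\}.$$
We set $P^{(0)}=P$ and $P^{(t+1)}=(P^{(t)})'$. The {\em Chv\'atal rank} of $P$
is the least $t$ with $P^{(t)}=P_I$. For cuts from $k$ rows we use the lattice
closure of Dash, G\"unl\"uk and Mor\'an~\cite{DGM},
\begin{equation}\label{eq:Lk}
L_k(P)=\bigcap_{\pi\in\Z^{k\times n}}\conv\{x\in P\st \pi x\in\Z^k\}.
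\end{equation}
Every minimal inequality for~\eqref{eq:rows} is valid for $L_k(P)$, whatever
the basis, the matrix $\pi$ and the set $S$. The set $L_1(P)$ is the split
closure of Cook, Kannan and Schrijver~\cite{CKS}. The {\em $k$-row rank} of $P$
is the least number of applications of $L_k$ that turn $P$ into $P_I$.

Denote by $\rho_0(n,u)$ the largest Chv\'atal rank of a rational polytope in
$[0,u]^n$, and by $\rho_k(n,u)$, $k\geq1$, the largest $k$-row rank. All these
closures are monotone, and $P_I\subseteq L_k(P)\subseteq P'$. Hence
\begin{equation}\label{eq:compare}\rho_k(n,u)\leq\rho_0(n,u).\end{equation}

Most earlier work concerns $u=1$. Bockmayr, Eisenbrand, Hartmann and
Schulz~\cite{BEHS} prove $\rho_0(n,1)=O(n^3\log n)$, and Eisenbrand and
Schulz~\cite{ES} improve this to $O(n^2\log n)$. Rothvo{\ss} and
Sanit\`a~\cite{RS} prove $\rho_0(n,1)=\Omega(n^2)$. To our knowledge, the
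factor $\log n$ between these bounds has remained. Split cuts are much faster
in this case: $\rho_1(n,1)=n$, by results of Balas~\cite{Balas} and of
Cornu\'ejols and Li~\cite{CL}. These upper bounds use the fact that fixing a
binary variable defines a face, which fails for general integer variables. The
classical bound of Cook, Coullard and Tur\'an~\cite{CCT}, for polyhedra without
integral points, is exponential in $n$. Conforti, Del Pia, Di Summa and
Faenza~\cite{CDDF} show that the split rank is not bounded in terms of $n$
alone.

We prove that, for fixed $u$ and $k$,
\begin{align*}
\rho_0(n,u)&=\Theta(n^2) &&\mbox{if } u\in\{1,2\},\\
\rho_k(n,u)&=\Theta(n^2\log n) &&\mbox{if } u\geq3 \mbox{ and } k\geq0 .
\end{align*}
So the logarithm can be removed for binary programs, and it is necessary as
soon as the variables take four values. From that point on, minimal
inequalities from a fixed number of rows save at most a constant factor over
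Gomory's cuts in the worst case.

The upper bounds are proved in Section~\ref{sec:upper}. The main new tool is a
quantitative form of the lemma, used in~\cite{BCCZ}, that a half-line leaving
an integral point passes arbitrarily close to other integral points. In
Section~\ref{sec:lower} we construct a polytope in $[0,3]^n$ whose $k$-row rank
is $\Omega(n^2\log n/k)$.

\section{Rounds of Gomory cuts}\label{sec:upper}

The known bounds for the unit cube are the following.

\begin{theorem}[Eisenbrand and Schulz~\cite{ES}, Rothvo{\ss} and
Sanit\`a~\cite{RS}]\label{thm:known}
Every rational polytope in $[0,1]^n$ has Chv\'atal rank $O(n^2\log n)$, and
some have Chv\'atal rank $\Omega(n^2)$.
\end{theorem}

Our first theorem improves the upper bound to the order of the lower bound, and
it treats cubes of every size. Logarithms are to base $2$, and all implied
constants are absolute.

\begin{theorem}\label{thm:upper}
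Let $u$ be a positive integer and $P\subseteq[0,u]^n$ a rational polytope.
\begin{itemize}
\item[(i)] If $u\leq2$, the Chv\'atal rank of $P$ is at most
$25un^2+2n\log(nu)+2n+6$.
\item[(ii)] For every $u$, the Chv\'atal rank of $P$ is $O(n^2u^2\log(2nu))$.
\end{itemize}
In case (i), moreover, every inequality $cx\leq\beta$ with
$c\in\Z^n\setminus\{0\}$ that is valid for $P_I$ is valid for $P^{(t)}$ with
$t=O(n\log(2\|c\|_\infty))$.
\end{theorem}

Two ideas in the proof come from~\cite{BEHS,ES}. An inequality is derived
through a sequence of approximations of its normal vector, and one argues by
induction on the faces of the cube. In those papers the approximations are
obtained by truncating binary expansions. There are $O(n\log n)$ of them, and
each costs $O(n)$ rounds. For (i) we choose them differently, so that their
errors have a small sum. Diophantine approximation also underlies the lower
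bound in~\cite{RS}. For (ii) we replace the faces of the cube by the Voronoi
cells of $\Z^n$.

The proof rests on four lemmas, of which the first is classical. We count the
empty set as a face and put $\emptyset'=\emptyset$.

\begin{lemma}[Schrijver~\cite{Schrijver}]\label{lem:face}
If $P$ is a rational polytope, then $P'$ is a rational polytope contained in
$P$, and $F'=P'\cap F$ for every face $F$ of $P$.
\end{lemma}

\begin{lemma}\label{lem:kill}
Let $P$ be a rational polytope on which $cx\leq\beta+1$ holds, where
$c\in\Z^n$ and $\beta\in\Z$. Suppose that $F=\{x\in P\st cx=\beta+1\}$ contains
no integral point, and that some $g\in\Z^n$ satisfies $\|x-g\|_\infty<1$ for
all $x\in F$. Then $cx\leq\beta$ holds on $P^{(2)}$.
\end{lemma}
\begin{proof}
Since $F$ is compact, the cuts with normals $\pm e_1,\ldots,\pm e_n$ show that
$F'\subseteq\{g\}$. As $F'\subseteq F$ and $g\notin F$, we get $F'=\emptyset$.
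By Lemma~\ref{lem:face}, $cx<\beta+1$ holds on the compact set $P'$. A second
round gives $cx\leq\beta$.
\end{proof}

\begin{lemma}\label{lem:size}
If $\emptyset\neq X\subseteq\{0,\ldots,u\}^n$, then $\conv(X)$ is described by
inequalities $cx\leq\beta$ with $c\in\Z^n\setminus\{0\}$ and
$\|c\|_\infty\leq(nu)^n$.
\end{lemma}
\begin{proof}
Choose a set $E$ of standard unit vectors that is a basis of a complement of
the linear space parallel to $\aff(X)$. Then $\aff(X)$ is the intersection of
the hyperplanes $\aff(X)+\langle E\setminus\{e\}\rangle$, $e\in E$. Within
$\aff(X)$, each facet $F$ of $\conv(X)$ is defined by the hyperplane
$\aff(F)+\langle E\rangle$. Each of these hyperplanes is parallel to $n-1$
linearly independent integral vectors with entries in $[-u,u]$. By Cramer's
rule it has an integral normal vector with entries of absolute value at most
$(n-1)!\,u^{n-1}$.
\end{proof}

For the next lemma, cut a half-line into pieces whose lengths double. We show
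that the distances from all the pieces to $\Z^n$ add up to $O(n)$.

\begin{lemma}\label{lem:dirichlet}
Let $r\in\R^n$. For $j\in\Z$ let
$$\delta_j=\min\{\|\lambda r-a\|_\infty\st 2^j\leq\lambda\leq2^{j+1},\
a\in\Z^n\}.$$
Then $\sum_{j\in\Z}\delta_j\leq 5n/2$.
\end{lemma}
\begin{proof}
Fix $0<\varepsilon<1/2$. Let $I$ be a finite set of integers, all of the same
parity, such that $\delta_j>\varepsilon$ for all $j\in I$. For $A\subseteq I$
put $\lambda_A=\sum_{j\in A}3\cdot2^{j-1}$. Let $A\neq B$ be subsets of $I$,
and let $j$ be the largest element of their symmetric difference. Then
$|\lambda_A-\lambda_B|$ differs from $3\cdot2^{j-1}$ by at most
$$3\cdot2^{j-1}\left(\tfrac14+\tfrac1{16}+\cdots\right)=2^{j-1},$$
so it lies in $[2^j,2^{j+1}]$. Hence $\lambda_Ar-\lambda_Br$ is at
$\ell_\infty$-distance more than $\varepsilon$ from $\Z^n$. The cubes of side
$\varepsilon$ centered at the points $\lambda_Ar$ therefore have disjoint
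images in $\R^n/\Z^n$. Comparing volumes gives $2^{|I|}\varepsilon^n\leq1$.

Taking both parities into account, at most $2n\log(1/\varepsilon)$ indices $j$
satisfy $\delta_j>\varepsilon$. Since $\delta_j\leq1/2$ for all $j$,
$$\sum_{j}\delta_j=\int_0^{1/2}|\{j\st\delta_j>\varepsilon\}|\,d\varepsilon
\leq 2n\int_0^{1/2}\log\frac1\varepsilon\,d\varepsilon
=n\Big(1+\frac1{\ln2}\Big)<\frac{5n}2. \qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $X=P\cap\Z^n$. We begin with (i), so assume $u\leq2$. A {\em chain of
length $N$} is a sequence of inequalities $c^sx\leq\beta_s$, $s=0,\ldots,N$,
with integral coefficients and right-hand sides, such that
\begin{itemize}
\item all of them are valid for $X$, and inequality $0$ is $0x\leq0$;
\item for $s\geq1$, every $x\in[0,u]^n$ that satisfies inequality $s-1$
satisfies $c^sx\leq\beta_s+1$.
\end{itemize}

\begin{claim}\label{cl:pipeline}
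The last inequality of a chain of length $N$ holds on $P^{(2N+2n)}$.
\end{claim}

We prove by induction on $s+d$ that inequality $s$ holds on
$P^{(2s+2d)}\cap\Phi$ for every $d$-dimensional face $\Phi$ of $[0,u]^n$. This
is clear when $s=0$. It is also clear when $d=0$, because then
$P\cap\Phi\subseteq X$.

Let $s,d\geq1$ and $Q=P^{(2s+2d-2)}\cap\Phi$. By induction, inequality $s-1$
holds on $Q$, and therefore so does $c^sx\leq\beta_s+1$. Let
$F=\{x\in Q\st c^sx=\beta_s+1\}$. Since inequality $s$ is valid for $X$, the
set $F$ has no integral point. Again by induction, inequality $s$ holds on the
intersection of $Q$ with each facet of $\Phi$. Thus $F$ lies in the relative
interior of $\Phi$. Let $g$ be the point of $\Phi$ whose free coordinates all
equal $1$. Since $u\leq2$, we have $\|x-g\|_\infty<1$ for every $x$ in the
relative interior of $\Phi$. By Lemma~\ref{lem:kill}, inequality $s$ holds on
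$Q^{(2)}$, and $Q^{(2)}=P^{(2s+2d)}\cap\Phi$ by Lemma~\ref{lem:face}. The claim
is the case $s=N$, $d=n$. \hfill$\diamond$

\begin{claim}\label{cl:chain}
Let $X\neq\emptyset$, $c\in\Z^n\setminus\{0\}$ and
$J=\lceil\log\|c\|_\infty\rceil+2$. There is a chain of length at most
$J+\frac52un\min\{5n,J\}$ that ends with $cx\leq\max_{y\in X}cy$.
\end{claim}

For $j=1,\ldots,J$ choose $\lambda_j\in[2^{-j},2^{1-j}]$ and $a^j\in\Z^n$ so as
to minimize $\varepsilon_j=\|\lambda_jc-a^j\|_\infty$. We may take
$\lambda_1=1$ and $a^1=c$. We may also take $a^J=0$, because
$\|\lambda_Jc\|_\infty\leq1/2$. Each $\varepsilon_j$ is at most $1/2$, so
Lemma~\ref{lem:dirichlet} gives
\begin{equation}\label{eq:errors}
\sum_{j=1}^J\varepsilon_j\leq\tfrac12\min\{5n,J\}.
\end{equation}
Put $b_j=\max_{y\in X}a^jy$. Fix $j<J$, and let
$\mu=\lambda_j/\lambda_{j+1}\in[1,4]$. The vector
$$e=a^j-\mu a^{j+1}=(a^j-\lambda_jc)-\mu(a^{j+1}-\lambda_{j+1}c)$$
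satisfies $\|e\|_\infty\leq\varepsilon_j+4\varepsilon_{j+1}$. Let
$\bar x\in X$ attain $b_{j+1}$. If $x\in[0,u]^n$ and $a^{j+1}x\leq b_{j+1}$,
then
$$a^jx\leq\mu a^{j+1}\bar x+ex=a^j\bar x+e(x-\bar x)\leq b_j+\gamma_j,$$
where $\gamma_j=\lfloor un(\varepsilon_j+4\varepsilon_{j+1})\rfloor+1$.

Now start from $a^Jx\leq b_J$, which is $0x\leq0$. For $j=J-1,\ldots,1$ in
turn, append the $\gamma_j$ inequalities
$$a^jx\leq b_j+\gamma_j-1,\quad a^jx\leq b_j+\gamma_j-2,\quad\ldots,\quad
a^jx\leq b_j.$$
The result is a chain ending with $cx\leq b_1$. Its length is
$\sum_j\gamma_j\leq J+5un\sum_j\varepsilon_j$, and \eqref{eq:errors} proves the
claim. \hfill$\diamond$
\bigskip

If $X=\emptyset$, then $0x\leq0$, $0x\leq-1$ is a chain, so
$P^{(2n+2)}=\emptyset$. If $X\neq\emptyset$, the two claims show that
$cx\leq\max_{y\in X}cy$ holds after
$$2n+2J+5un\min\{5n,J\}$$
rounds. This proves the last statement of the theorem. By
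Lemma~\ref{lem:size}, to describe $P_I$ we only need vectors $c$ with
$J\leq n\log(nu)+3$. This proves (i).
\bigskip

We turn to (ii), where $u$ is arbitrary. For $g\in\{0,\ldots,u\}^n$ let
$$\ell_g(x)=\sum_{i=1}^n\big(x_i(x_i-u)-(x_i-g_i)^2\big)
=(2g-u\one)x-\|g\|_2^2,$$
and let $\varphi=\max_g\ell_g$. Each $\ell_g$ is affine with integral
coefficients, so $\varphi$ takes integral values on $\Z^n$. For $x\in[0,u]^n$
the maximum is attained exactly by the points $g$ nearest to $x$, that is, by
those with $\|x-g\|_\infty\leq1/2$. It follows that
$$-R\leq\varphi\leq0\quad\mbox{on }[0,u]^n,\qquad\mbox{where } R=nu^2.$$

\begin{claim}\label{cl:voronoi}
Let $a\in\Z^n$ and $b\in\Z$, and let $\gamma,t\geq0$ be integers. If
$ax+\varphi(x)\leq b$ on $X$ and $ax+\varphi(x)\leq b+\gamma$ on $P^{(t)}$,
then $ax+\varphi(x)\leq b$ on $P^{(t+2\gamma)}$.
\end{claim}

By induction on $\gamma$ it is enough to treat $\gamma=1$. Fix $g$. The
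inequality $ax+\ell_g(x)\leq b+1$ has integral coefficients and holds on
$P^{(t)}$. Suppose that $x\in P^{(t)}$ satisfies it with equality. Then
$\ell_g(x)=\varphi(x)$, so $\|x-g\|_\infty\leq1/2$. Moreover
$ax+\varphi(x)=b+1$, so $x$ is not integral. By Lemma~\ref{lem:kill},
$ax+\ell_g(x)\leq b$ holds on $P^{(t+2)}$. This is true for every $g$.
\hfill$\diamond$
\bigskip

If $X=\emptyset$, Claim~\ref{cl:voronoi} with $a=0$, $b=-R-1$ and $\gamma=R+1$
gives $P^{(2R+2)}=\emptyset$. Assume now that $X\neq\emptyset$. Let
$c\in\Z^n\setminus\{0\}$ with $\|c\|_\infty\leq(nu)^n$, and let
$\beta=\max_{y\in X}cy$. For $j\geq0$, obtain $a^j$ from $2^{-j}(R+1)c$ by
rounding each entry toward zero. Then $a^0=(R+1)c$, and $a^J=0$ for some
$J=O(n\log(2nu))$. Put $b_j=\max_{y\in X}(a^jy+\varphi(y))$.

Since $\varphi\leq0\leq b_J+R$ on $P$, Claim~\ref{cl:voronoi} shows that
$a^Jx+\varphi(x)\leq b_J$ holds after $2R$ rounds. Fix $j<J$. The vector
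$e=a^j-2a^{j+1}$ has entries in $\{0,\pm1\}$. Let $\bar x\in X$ attain
$b_{j+1}$. If $x\in[0,u]^n$ and $a^{j+1}x+\varphi(x)\leq b_{j+1}$, then
\begin{align*}
a^jx+\varphi(x)&=2\big(a^{j+1}x+\varphi(x)\big)+ex-\varphi(x)\\
&\leq 2\big(a^{j+1}\bar x+\varphi(\bar x)\big)+ex-\varphi(x)\\
&=a^j\bar x+\varphi(\bar x)+e(x-\bar x)+\varphi(\bar x)-\varphi(x)\\
&\leq b_j+nu+R\leq b_j+2R.
\end{align*}
By Claim~\ref{cl:voronoi}, $4R$ further rounds give
$a^jx+\varphi(x)\leq b_j$. After $2R+4RJ$ rounds in all, we have
$$(R+1)cx\leq b_0-\varphi(x)\leq(R+1)\beta+R.$$
Thus $cx\leq\beta+R/(R+1)$, and one more round gives $cx\leq\beta$. By
Lemma~\ref{lem:size}, the rank of $P$ is at most
$2R+4RJ+1=O(n^2u^2\log(2nu))$.
\end{proof}

\begin{corollary}\label{cor:binary}
$\rho_0(n,1)=\Theta(n^2)$ and $\rho_0(n,2)=\Theta(n^2)$.
\end{corollary}
\begin{proof}
Combine Theorem~\ref{thm:upper}(i) with the lower bound in
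Theorem~\ref{thm:known}.
\end{proof}

\begin{remark}
Theorem~\ref{thm:upper} holds for every compact convex set $K\subseteq[0,u]^n$.
Indeed, separating the missing integral points one at a time gives a rational
polytope $P$ with $K\subseteq P\subseteq[0,u]^n$ and $P\cap\Z^n=K\cap\Z^n$.
Then $P_I\subseteq K^{(t)}\subseteq P^{(t)}$ for every $t$.
\end{remark}

\section{Rounds of minimal inequalities}\label{sec:lower}

We now show that Theorem~\ref{thm:upper}(ii) has the right order in $n$ already
for $u=3$, and even for the stronger closures~\eqref{eq:Lk}.

\begin{theorem}\label{thm:lower}
For every $n\geq28$ there is a rational polytope $P\subseteq[0,3]^n$ whose
$k$-row rank is at least
$$\left\lfloor\frac{n-4}{24k}\right\rfloor
\left(\frac n{16}\log\frac n2-1\right)$$
for every $k\geq1$.
\end{theorem}

The polytope contains a sequence of $\Omega(n\log n)$ slices without integral
points. Removing one slice takes $\Omega(n/k)$ rounds. As long as the center of
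a slice is present, convexity keeps a large part of the next slice in place, so
these times add up. The argument for a single slice adapts one of Chv\'atal,
Cook and Hartmann~\cite{CCH}, which was extended to split cuts in~\cite{CL}.

The slices are indexed by a long sequence of geometrically decreasing subset
sums. Goemans showed that such a sequence in $\R^p$ has length $O(p\log p)$,
and Goldmann showed, using a technique of H{\aa}stad~\cite{Hastad}, that this
order is attained; see Radzik~\cite{Radzik}. We include a proof of the latter
fact.

\begin{lemma}\label{lem:halving}
For every $p\geq4$ there exist $w\in\R^p$ and $z^1,\ldots,z^L\in\{0,1\}^p$,
with $L\geq\frac p8\log p$, such that $wz^j>0$ for all $j$ and
$2wz^{j+1}\leq wz^j$ for $j<L$.
\end{lemma}
\begin{proof}
Choose $d$ with $p/2<2^{d+1}\leq p$. We work with real functions of
$\xi\in\{\pm1\}^d$, with inner product
$\langle F,G\rangle=2^{-d}\sum_\xi F(\xi)G(\xi)$. The functions
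$\chi_A=\prod_{i\in A}\xi_i$, $A\subseteq\{1,\ldots,d\}$, are orthonormal. Let
$\nu(A)=\sum_{i\in A}2^{i-1}$, $M=2^{d+2}$ and $W=\sum_AM^{\nu(A)}\chi_A$. For
$0\leq t\leq|A|$, let $A_t$ consist of the $t$ smallest elements of $A$, and
define
$$G_{A,t}=\chi_A\prod_{i\in A_t}\frac{1-\xi_i}2
=2^{-t}\sum_{B\subseteq A_t}(-1)^{|B|}\chi_{A\setminus B},\qquad
h(A,t)=\langle W,G_{A,t}\rangle.$$
Each $G_{A,t}$ takes values in $\{0,\pm1\}$. Since
$\nu(A\setminus B)\leq\nu(A)-1$ for $\emptyset\neq B\subseteq A$,
\begin{equation}\label{eq:h}
h(A,t)\geq2^{-t}\big(M^{\nu(A)}-2^dM^{\nu(A)-1}\big)\geq2M^{\nu(A)-1}>0.
\end{equation}

List the pairs $(A,t)$ by decreasing $\nu(A)$, and for each $A$ by increasing
$t$. We check that $h$ drops by a factor of at least $2$ at each step. If
$t<|A|$ and $A_{t+1}=A_t\cup\{i\}$, then
$$2G_{A,t+1}-G_{A,t}=-\xi_iG_{A,t}=-G_{A\setminus\{i\},t}.$$
So $2h(A,t+1)-h(A,t)<0$ by~\eqref{eq:h}. If $\nu(B)=\nu(A)-1$, then
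$2h(B,0)=2M^{\nu(A)-1}\leq h(A,|A|)$, again by~\eqref{eq:h}.

The list has $\sum_A(|A|+1)=(d+2)2^{d-1}\geq\frac p8\log p$ entries. Let $z^j$
consist of the positive part and the negative part of the $j$th function, let
$w=2^{-d}(W,-W)$, and pad these vectors of length $2^{d+1}$ with zeros. Then
$wz^j$ is the $j$th value of $h$.
\end{proof}

The next lemma is a special case of a theorem of Olson~\cite{Olson}.

\begin{lemma}\label{lem:olson}
Let $v_i$, $i\in I$, be finitely many vectors in $\Z^k$. There is a set
$I_0\subseteq I$ with $|I_0|\leq2k$ and $\sum_{i\in I\setminus I_0}v_i\in3\Z^k$.
\end{lemma}
\begin{proof}
Let $I_0$ be a smallest set with the second property, and suppose $|I_0|>2k$.
The system $\sum_{i\in I_0}v_it_i^2\equiv0\pmod3$ consists of $k$ quadratic
forms in more than $2k$ variables. By the Chevalley--Warning theorem it has a
nonzero solution modulo $3$. Since $t_i^2\equiv1$ on the support of this
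solution, the support can be removed from $I_0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $\sigma=\lfloor(n-4)/12\rfloor$, $m=6\sigma+1$ and $p=n-m-1$. Then
$p\geq n/2$. Take $w$ and $z^1,\ldots,z^L$ from Lemma~\ref{lem:halving}, so
that $L\geq\frac n{16}\log\frac n2$. Put $\theta_j=1$ for odd $j$ and
$\theta_j=2$ for even $j$. In $\R\times\R^p$ define
$$v^j=(\theta_j,z^j)\quad(1\leq j\leq L),\qquad
q^j=2v^{j+1}-v^j\quad(1\leq j<L),$$
and let $T=\conv\{v^1,q^1,\ldots,q^{L-1}\}$. The first coordinate of $q^j$,
which we call $\eta_j$, is $0$ or $3$. The remaining coordinates of $q^j$ form
a vector $z\in\{-1,0,1,2\}^p$ with $wz\leq0$. Let
$$P=\Big\{(y,\theta,z)\in\R^m\times\R\times\R^p\ \Big|\ (\theta,z)\in T,\ \
y\in[-1,2]^m,\ \ \sum_{i=1}^m\big|y_i-\tfrac\theta3\big|\leq2\sigma\Big\}.$$
This is a rational polytope. An integral translation, which does not change the
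rank, moves it into $[0,3]^n$.

\begin{claim}\label{cl:valid}
The inequality $wz\leq0$ is valid for $P_I$.
\end{claim}

Let $(y,\theta,z)\in P$ with $y$ and $\theta$ integral, and suppose $wz>0$.
When $(\theta,z)$ is written as a convex combination of
$v^1,q^1,\ldots,q^{L-1}$, the weight of $v^1$ must be positive. Hence
$0<\theta<3$, so $\theta\in\{1,2\}$. But then
$\sum_i|y_i-\theta/3|\geq m/3>2\sigma$, a contradiction. \hfill$\diamond$

\begin{claim}\label{cl:integral}
Every point of $P$ of the form $(y,q^j)$ belongs to $P_I$.
\end{claim}

The number $\eta_j/3$ is $0$ or $1$. Fix the signs of the differences
$y_i-\eta_j/3$. In the variables $e_i=|y_i-\eta_j/3|$, the constraints on $y$
read $0\leq e_i\leq b_i$ and $\sum_ie_i\leq2\sigma$, with $b_i\in\{1,2\}$. This
system defines an integral polytope, and $q^j$ is integral. \hfill$\diamond$
\bigskip

For $s\geq0$, let $A_j(s)$ be the set of points $(y,v^j)$ such that at most $s$
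coordinates of $y$ lie in $\{0,1\}$ and all the others equal $\theta_j/3$. The
set $A_j(0)$ consists of the single point $x^j=(\frac{\theta_j}3\one,v^j)$.

\begin{claim}\label{cl:next}
Let $j<L$. A convex set that contains $P_I$ and $x^j$ also contains
$A_{j+1}(\sigma)$.
\end{claim}

Let $x=(y,v^{j+1})\in A_{j+1}(\sigma)$. Then $2x-x^j=(y',q^j)$, where
$y'=2y-\frac{\theta_j}3\one$. If $y_i=\theta_{j+1}/3$, then $y'_i=\eta_j/3$.
For the other indices, of which there are at most $\sigma$, we have
$y_i\in\{0,1\}$. For these, $y'_i\in[-1,2]$ and
$$|y'_i-\eta_j/3|=2\,|y_i-\theta_{j+1}/3|\leq4/3.$$
Therefore $(y',q^j)\in P$, and $(y',q^j)\in P_I$ by Claim~\ref{cl:integral}.
The point $x$ is the midpoint of $x^j$ and $(y',q^j)$. \hfill$\diamond$

\begin{claim}\label{cl:survive}
If a convex set $K$ contains $A_j(s+2k)$, then $L_k(K)$ contains $A_j(s)$.
\end{claim}

Let $x=(y,v^j)\in A_j(s)$ and $I=\{i\st y_i=\theta_j/3\}$. All coordinates of
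$x$ outside $I$ are integral. Let $\pi\in\Z^{k\times n}$, with columns $\pi_i$.
By Lemma~\ref{lem:olson} there is $I_0\subseteq I$ with $|I_0|\leq2k$ and
$\sum_{i\in I\setminus I_0}\pi_i\in3\Z^k$. Obtain $x^-$ from $x$ by setting all
coordinates in $I_0$ to $0$, and $x^+$ by setting them all to $1$. Both points
lie in $A_j(s+2k)\subseteq K$. Modulo $\Z^k$,
$$\pi x^-\equiv\pi x^+\equiv\frac{\theta_j}3\sum_{i\in I\setminus I_0}\pi_i
\equiv0.$$
Since $x=(1-\frac{\theta_j}3)x^-+\frac{\theta_j}3x^+$, the point $x$ lies in
$\conv\{x'\in K\st\pi x'\in\Z^k\}$. This holds for every $\pi$.
\hfill$\diamond$
\bigskip

Let $P_t$ be the result of applying $L_k$ to $P$ $t$ times. Each $P_t$ is
convex and contains $P_I$. Put
$\tau=\lfloor\sigma/(2k)\rfloor=\lfloor(n-4)/(24k)\rfloor$. Suppose that
$x^j\in P_t$ and $j<L$. Claim~\ref{cl:next} gives
$A_{j+1}(2k\tau)\subseteq A_{j+1}(\sigma)\subseteq P_t$, and $\tau$
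applications of Claim~\ref{cl:survive} give $x^{j+1}\in P_{t+\tau}$. Since
$x^1\in P$, it follows that $x^L\in P_{(L-1)\tau}$. On the other hand
$wz^L>0$, so $x^L\notin P_I$ by Claim~\ref{cl:valid}. The $k$-row rank of $P$
is therefore greater than $(L-1)\tau$.
\end{proof}

\begin{corollary}\label{cor:general}
For all fixed $u\geq3$ and $k\geq0$ we have $\rho_k(n,u)=\Theta(n^2\log n)$. In
particular, this is the order of both the largest Chv\'atal rank and the
largest split rank in $[0,u]^n$.
\end{corollary}
\begin{proof}
The upper bound follows from Theorem~\ref{thm:upper}(ii)
and~\eqref{eq:compare}. The lower bound follows from Theorem~\ref{thm:lower}
when $k\geq1$, and then from~\eqref{eq:compare} when $k=0$.
\end{proof}

\begin{example}
The simplest sequence with the halving property is $z^j=e_j$, $j=1,\ldots,p$,
with $w_j=2^{-j}$. Here $q^j=(\eta_j,2e_{j+1}-e_j)$, and the construction gives
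a polytope in a translate of $[0,3]^n$ with split rank greater than
$(p-1)\lfloor\sigma/2\rfloor=\Omega(n^2)$. Thus the linear bound for binary
programs already fails for this polytope. Lemma~\ref{lem:halving} is needed
only for the factor $\log n$.
\end{example}

\begin{remark}
The proof of Claim~\ref{cl:valid} uses only the integrality of $y$ and
$\theta$. More precisely, it uses that the convex set
$\{(y,\theta)\st0\leq\theta\leq3,\ \sum_i|y_i-\theta/3|\leq2\sigma\}$ has no
integral point in its interior. So a single round of cuts from $m+1\leq n/2$
rows yields $wz\leq0$, whereas cuts from at most $(n-4)/24$ rows need
$\Omega(n\log n)$ rounds. The formulation also matters. If each variable is
encoded by two binary variables, $2n$ rounds of split cuts suffice
by~\cite{Balas}.
\end{remark}

Corollaries~\ref{cor:binary} and~\ref{cor:general} settle the dependence on $n$
in all cases except the $k$-row rank for $u=2$, $k\geq1$, where
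\eqref{eq:compare} gives the upper bound $O(n^2)$. We have not determined the
exact dependence on $u$ and $k$ when they grow with $n$.

\end{document}
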